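\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb, enumerate}
\usepackage[authoryear, round]{natbib}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}

\newcommand{\argmin}{\operatorname{argmin}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CV}{\mathrm{CV}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bh}{\hat{\beta}}
\newcommand{\bt}{\tilde{\beta}}
\newcommand{\hu}{\hat{u}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\mg}{\mathcal{G}}

\begin{document}
\title[Cross-validation under arbitrary convex penalties]{A sharp oracle inequality for cross-validation under arbitrary convex penalties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An oracle inequality is proved for $K$-fold cross-validation followed by refitting on the whole sample, in regression with a Gaussian design. It allows any convex penalties added to the residual norm, any covariance, any dimension, and non-Gaussian, heteroskedastic or dependent errors. The benchmark is the best candidate that does not interpolate the data. The leading constant is $K/(K-1)$ when that candidate is consistent, and it cannot be improved. The usual way of transferring the Lasso penalty from the folds to the whole sample is shown to lose a factor of order $\log p$ on some designs.
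\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Abstract theory}\label{general}
Suppose that
\[
Y = X\beta+\ve\,,
\]
where the rows of the $n\times p$ matrix $X$ are i.i.d.\ $N_p(0,\Sigma)$, and $\ve$ is a nonzero vector that is independent of $X$. The statistician sees only $X$ and $Y$. No condition is placed on $p$, on $\beta$, or on $\Sigma\neq 0$, which may be singular. We condition on $\ve$, and so regard it as a fixed vector. Writing $\|\cdot\|$ for the Euclidean norm, let
\[
\sigma^2 := \frac{\|\ve\|^2}{n}\,, \qquad R(b) := (b-\beta)^T\Sigma(b-\beta)\,.
\]
Thus $R(b)$ is the excess error of predicting a new response using $b$. Throughout, $C$ and $c$ are positive universal constants whose values may vary.

When $p$ is large, $\beta$ is estimated by penalizing some norm, and someone has to decide how heavily. \cite{chatterjee15} proposed a rule that does this for an arbitrary norm. He did not know whether it has any general optimality property, and in his simulations it predicted less well than 10-fold cross-validation. Cross-validation is also the rule that is used in practice. But, as he pointed out, little is known about the estimator that it produces.

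The difficulty lies in the last step. Cross-validation compares the candidates using fits to parts of the data, and this comparison is well understood; see \cite{vdv06} and \cite{lecuemitchell12}. The fits are then thrown away, and the winning penalty is applied to all of the data. The final estimator has therefore never been validated. It is usually controlled by assuming that the fit is stable, or by a special analysis of one penalty on well-conditioned designs.

The goal of this section is to show that neither is needed, provided that the penalty is added to the norm of the residual, with no squaring and no normalization by the sample size. Call $g:\rr^p\to\rr$ a \emph{penalty} if it is convex and tends to infinity at infinity. For $S\subseteq [n]:=\{1,\ldots,n\}$, let $X_S$, $Y_S$ and $\ve_S$ consist of the rows indexed by $S$, and let
\begin{equation}\label{fit}
\bh_{S,g}\in \argmin\{\|Y_S-X_Sb\| + g(b): b\in \rr^p\}\,.
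\end{equation}
Ties are broken measurably, using only $X_S$ and $Y_S$. We say that this fit \emph{interpolates} if $X_S\bh_{S,g}=Y_S$. Given a finite family $\mg$ of penalties, chosen independently of $X$, and a divisor $K\ge 2$ of $n$, the procedure is the following.
\vskip.2in
\hrule
\begin{enumerate}[\indent Step 1:]
\item Split $[n]$ into folds $I_1,\ldots,I_K$ of equal size, independently of $X$. Let $S_k := [n]\setminus I_k$.
\item For each $g\in \mg$, compute \eqref{fit} for $S=[n],S_1,\ldots,S_K$. Call $g$ \emph{admissible} if none of these fits interpolates.
\item Let $\hat{g}$ minimize $\CV(g) := n^{-1}\sum_{k}\|Y_{I_k}-X_{I_k}\bh_{S_k,g}\|^2$ among admissible $g$.
\item Let $\bh := \bh_{[n],\hat{g}}$. If no penalty is admissible, let $\bh:=0$.
\end{enumerate}
\hrule
\vskip.2in
Suppose that $\mg$ consists of multiples $\lambda N$ of a norm $N$. The optimality conditions show that $\bh$ also minimizes $\frac12\|Y-Xb\|^2+\hat{\lambda}\|Y-X\bh\|N(b)$. So $\bh$ is an ordinary penalized least squares estimator, and only the labeling of the path has changed. Step 2 discards the end of the path, where the residual vanishes. If the rank of $\Sigma$ is less than $n-n/K$, then almost surely nothing is discarded.

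Besides $\sigma$, the errors enter the theory only through the number
\[
\gamma := \max_{1\le k\le K}\biggl|\frac{\sigma_{S_k}^2}{\sigma^2}-1\biggr|\,, \qquad \text{where}\quad \sigma_S^2 := \frac{\|\ve_S\|^2}{|S|}\,.
\]
If the folds are chosen uniformly at random, the variance formula for sampling without replacement gives $\ee(\gamma^2)\le 4\max_i \ve_i^2/\|\ve\|^2$. So $\gamma$ is small unless a single error carries a substantial share of $\|\ve\|^2$. For i.i.d.\ errors with finite variance, $\gamma\to0$ in probability even for nonrandom folds.

The theory rests on two facts. The first is that the error of a fit is determined by a deterministic problem in one variable. Let $W\sim N_p(0,\Sigma)$, and define
\begin{align*}
f_g(\rho) &:= \ee\bigl(\max\{W\cdot v - g(\beta+v): v^T\Sigma v\le \rho^2\}\bigr)\,,\\
r_{S,g} &:= \argmin\bigl\{(\|\ve_S\|^2+|S|\rho^2)^{1/2}-f_g(\rho): 0\le \rho\le 4\sigma\bigr\}\,.
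\end{align*}
The function $f_g$ is concave, so the minimizer is unique when $\ve_S\ne0$.
\begin{thm}\label{concthm}
Suppose that $|S|\ge n/2$ and $\sigma^2/2\le\sigma_S^2\le 2\sigma^2$. Take any penalty $g$, any $t\ge 1$ and any $\delta\in(0,1)$. With probability at least $1-40e^{-t}$, either $\bh_{S,g}$ interpolates, or
\[
\bigl|\min\{R(\bh_{S,g}),\,16\sigma^2\}-r_{S,g}^2\bigr|\le \delta\, r_{S,g}^2 + \frac{C\sigma^2t}{\delta^3n}\,.
\]
\end{thm}
The approximation is multiplicative, up to a term of parametric size, and it does not involve $p$, $\Sigma$ or $g$. The proof, given in Section \ref{proofs}, uses the comparison inequality of \cite{gordon85}. This way of computing regression errors is due to \cite{stojnic13}, \cite{oth13} and \cite{toh15}; see also \cite{han23} for convex constraints. The use of a concave function of the radius comes from \cite{chatterjee14}, and was extended to penalties by \cite{vdgw17}. The additional observation here is that a fit that does not interpolate has a dual solution on the unit \emph{sphere}. Applying Gordon's inequality on the sphere removes the need for any assumption that keeps the fit away from interpolation.

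The second fact is that $f_g$ does not depend on the sample size. This is what the form of \eqref{fit} achieves, and it makes different sample sizes comparable.
\begin{thm}\label{curvethm}
Suppose that $\gamma<1$. Take any penalty $g$, and write $r=r_{[n],g}$ and $r_k=r_{S_k,g}$. Then $r^2\le r_k^2/(1-\gamma)$. If $r^2<(K-1)\sigma^2$, then also
\[
r_k^2\le (1+\gamma)\,\frac{Kr^2}{K-1-r^2/\sigma^2}\,.
\]
\end{thm}
The first inequality says that refitting does no harm. The second bounds the cost of leaving out a fold. Together with Theorem \ref{concthm}, they give the main result of this paper.
\begin{thm}\label{mainthm}
There is a universal constant $C_0$ for which the following holds. Take any $\alpha\in(0,1/2]$ and $\delta\in(0,1/C_0]$, and let $t:=\log(K|\mg|/\alpha)$. Suppose that
\begin{equation}\label{hyp}
\gamma\le\delta \qquad\text{and}\qquad n\ge C_0Kt/\delta^3\,.
\end{equation}
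Let $R^*:=\min\{R(\bh_{[n],g}): g\in\mg \text{ is admissible}\}$, with $\min\emptyset=\infty$. Then with probability at least $1-\alpha$, either $R^*>\sigma^2/2$ or
\[
R(\bh)\le (1+C\delta)\,\frac{K}{K-1-R^*/\sigma^2}\,R^* + \frac{C\sigma^2Kt}{\delta^3n}\,.
\]
\end{thm}
Note that $R^*$ is the actual error of the best admissible fit to the whole sample, and not an upper bound for it. The inequality holds for each $\beta$ and $\Sigma$ separately, and $\mg$ may mix any number of different norms. If $R^*/\sigma^2\to0$ and the remainder is negligible, then cross-validation loses a factor of at most $K/(K-1)$. If $K$ also grows slowly, it loses nothing.

The leading factor is the best possible. To see this, take $\Sigma=I_p$ and standard Gaussian errors. Let $n\to\infty$ with $K$ fixed and $p/n$ equal to a constant less than $1/3$. Let $\mg$ consist of two multiples of the $\ell^1$ norm, one so small that its fits are within $o(1)$ of least squares, and one so large that its fits vanish. The error of least squares on $S$ is $p/(|S|-p)+o(1)$ in probability. Let $m=n-n/K$, and let $\|\beta\|^2$ be slightly smaller than $p/(m-p)$. Then cross-validation selects the zero fit, while $R^*\approx p/(n-p)$. So $R(\bh)/R^*$ can be made arbitrarily close to
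\[
\frac{n-p}{m-p} = \frac{K}{K-1-p/(n-p)}\,.
\]

To get explicit rates from Theorem \ref{mainthm}, one needs a good penalty that is admissible. For a norm $N$, let $N'(\beta;v)$ be its directional derivative at $\beta$, and let
\[
D(\lambda):=\ee\bigl(\sup\{W\cdot v-\lambda N'(\beta;v): v^T\Sigma v\le 1\}\bigr)\,.
\]
When $\Sigma=I_p$, this is the expected distance from $W$ to $\lambda\,\partial N(\beta)$, a quantity familiar from \cite{chandrasekaran12} and \cite{oth13}.
\begin{thm}\label{normthm}
Assume the hypotheses of Theorem \ref{mainthm}. Let $N$ be any norm, and take $\lambda_0>0$ with $D(\lambda_0)^2\le\delta n/C_0$. Suppose that $\lambda N\in\mg$ for some $\lambda$ between $(1+\delta)\lambda_0$ and $(1+2\delta)\lambda_0$. Then with probability at least $1-2\alpha$, the penalty $\lambda N$ is admissible and
\[
R(\bh)\le (1+C\delta)\,\frac{K}{K-1}\,\frac{\sigma^2D(\lambda_0)^2}{n} + \frac{C\sigma^2Kt}{\delta^3n}\,.
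\]
\end{thm}

\section{Application to high dimensional regression}\label{regsec}
Let $|b|_1$ be the $\ell^1$ norm. With $g(b)=\lambda|b|_1$, the fit \eqref{fit} is the square-root Lasso of \cite{bcw11}, or equivalently the scaled Lasso of \cite{sunzhang12}. It lies on the path of the Lasso of \cite{tibs96}. Theory recommends values of $\lambda$, but the best value depends on $\beta$, and on correlated designs it can be much smaller than the recommended one; see \cite{dhl17}.

The literature on the cross-validated Lasso is small. Risk bounds of slow-rate type were obtained by \cite{cj15} and \cite{hm17}. \cite{clc21} proved that, under conditions that include a lower bound on sparse eigenvalues, the squared error for an $s$-sparse $\beta$ is of order at most $s\log p\,\log(pn)/n$. This exceeds the minimax rate by a logarithmic factor. When $p$ is proportional to $n$, more precise results are available. \cite{mm21} treated $K$-fold cross-validation of the Lasso for isotropic Gaussian designs, \cite{patil21} treated ridge regression, and \cite{radmaleki20} treated smooth penalties. These results have additive error terms on the scale of the noise variance, and are not designed for comparing errors that tend to zero. As far as we know, no oracle inequality with a constant factor was available for the refitted Lasso with an arbitrary covariance.

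Theorem \ref{mainthm} gives such an inequality. It also gives the minimax rate, using a grid that depends only on $p$. Let $p\ge 3$, and let $\mg$ consist of the penalties $\lambda|b|_1$ for which $\lambda\le4\sqrt{\log p}$ is a nonnegative integer power of $1+1/\log p$. Then $t\le C\log\log p+\log(CK/\alpha)$.
\begin{thm}\label{lassothm}
Assume the hypotheses of Theorem \ref{mainthm}, with this $\mg$ and with $\delta\ge2/\log p$. Suppose that $\Sigma_{jj}\le1$ for all $j$, and that $\Sigma\succeq\nu I_p$ for some $\nu>0$. Suppose that $\beta$ has at most $s$ nonzero entries, where $1\le s\le p/2$ and $2s\log(ep/s)\le\nu\delta n/C_0$. Then with probability at least $1-2\alpha$,
\[
R(\bh)\le(1+C\delta)\,\frac{K}{K-1}\,\frac{2\sigma^2s\log(ep/s)}{\nu n}+\frac{C\sigma^2Kt}{\delta^3n}\,.
\]
\end{thm}
Suppose that $\Sigma=I_p$, $s/p\to0$ and $s\log p/n\to0$, and that the errors are i.i.d.\ with finite variance. If $K\to\infty$ with $K\le\sqrt{\log p}$, then letting $\alpha$ and $\delta$ tend to zero slowly gives
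\[
R(\bh)\le(2+o(1))\,\frac{\sigma^2s\log(p/s)}{n}
\]
with probability tending to one. By the lower bound of \cite{sucandes16} for Gaussian errors, no estimator has a smaller constant. Thus cross-validation is asymptotically minimax, with no knowledge of $s$, $\sigma$ or the error distribution. With ten folds, the bound is larger by a factor of $10/9$.

The standard implementation, for example that of \cite{fht10}, differs from ours. It computes
\begin{equation}\label{usual}
\bt_{S,\lambda}\in\argmin\biggl\{\frac{\|Y_S-X_Sb\|^2}{2|S|}+\lambda|b|_1: b\in\rr^p\biggr\}\,,
\end{equation}
chooses $\tilde{\lambda}$ from a grid $\Lambda$ by minimizing the cross-validation error of these fits, and reports $\bt_{[n],\tilde{\lambda}}$. Since good values of $\lambda$ in \eqref{usual} scale like $|S|^{-1/2}$, one expects $\tilde{\lambda}$ to be too large by a factor of about $\sqrt{K/(K-1)}$. This looks harmless. The next theorem shows that it is not, so that the analogue of Theorem \ref{mainthm} for \eqref{usual} is false with any constant.
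\begin{thm}\label{badthm}
Fix $K\ge2$. Let $p\to\infty$ through odd integers, let $n\ge Cp$ be a multiple of $K$, and let the errors be i.i.d.\ $N(0,1)$. Let $\Lambda$ be any set of at most $\sqrt{p}$ positive numbers that meets the interval $[x,\,x+x/(1000K)]$ whenever $1\le x\sqrt{n/\log p}\le3$. There exist $\Sigma$ with unit diagonal and $\beta$ with two nonzero entries such that, with probability tending to one,
\[
\min_{\lambda\in\Lambda}R(\bt_{[n],\lambda})\le\frac{C\log p}{n}\qquad\text{and}\qquad R(\bt_{[n],\tilde{\lambda}})\ge\frac{c(\log p)^2}{Kn}\,.
\]
\end{thm}
The idea of the example is as follows. The signal is a latent factor. It can be fitted with many weak proxies, whose noise averages out, or with one strong proxy, whose noise does not. The weak proxies are more expensive in $\ell^1$ norm, and the Lasso uses them only because they also fit some of the noise in $Y$. When the left-out fold is restored there is slightly less noise to fit, and at the same $\lambda$ the Lasso switches to the strong proxy. This design does not satisfy the eigenvalue condition of \cite{clc21}, so it does not show that their bound is sharp.

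Several matters are left open. \cite{chatterjee15} asked for an estimator that is not randomized and that tolerates non-Gaussian and heteroskedastic errors. The estimator $\bh$ has these properties, but his setting allows an arbitrary fixed design, whereas our proofs need a Gaussian design that is independent of the errors. Nothing is proved here about penalties that interpolate. Finally, the remainder in Theorem \ref{mainthm} grows with $K$, so leave-one-out cross-validation is not covered.

\section{Application to matrix estimation}\label{matsec}
Let $M$ be an unknown $l_1\times l_2$ matrix with $l_1\le l_2$. Suppose that we observe
\[
Y_i=\operatorname{tr}(A_i^TM)+\ve_i\,,\qquad 1\le i\le n\,,
\]
where the $A_i$ are i.i.d.\ centered Gaussian matrices. Listing the entries of each matrix as a vector puts this problem in the setting of Section \ref{general}, with $p=l_1l_2$. Let $\hat{M}$ be the resulting estimate. The family $\mg$ may contain multiples of the nuclear norm, of other Schatten norms, of entrywise norms, and of their sums. By Theorem \ref{mainthm}, $\hat{M}$ does nearly as well as the best admissible member, whatever the covariance of $A_i$. For matrices of low rank, the following bound is obtained.
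\begin{thm}\label{matthm}
Assume the hypotheses of Theorem \ref{mainthm}, and suppose that $\nu I_p\preceq\Sigma\preceq I_p$ for some $\nu>0$. Suppose that $\mg$ contains $\lambda$ times the nuclear norm for some $\lambda$ with $1+\delta\le\lambda/(\sqrt{l_1}+\sqrt{l_2})\le1+2\delta$. If $M$ has rank at most $s$, where $s\ge1$ and $4s(l_1+l_2)\le\nu\delta n/C_0$, then with probability at least $1-2\alpha$,
\[
R(\hat{M})\le(1+C\delta)\,\frac{K}{K-1}\,\frac{4\sigma^2s(l_1+l_2)}{\nu n}+\frac{C\sigma^2Kt}{\delta^3n}\,.
\]
\end{thm}
For $\Sigma=I_p$ and Gaussian errors, $\sigma^2s(l_1+l_2)/n$ is the minimax rate; see \cite{candesplan11}. The rate was known to be attainable by a suitably tuned nuclear norm penalty. The point here is that cross-validation attains it, even when it also has to choose among many other penalties.

\section{Proofs}\label{proofs}
\subsection{Proof of Theorem \ref{concthm}}
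Let $d$ be the rank of $\Sigma$, and write $\Sigma=B^TB$, where $B$ is $d\times p$. Fix $S$ and $g$, and let $m=|S|$. Then $X_S=\Gamma B$, where $\Gamma$ is an $m\times d$ matrix with i.i.d.\ $N(0,1)$ entries. For $u\in\rr^d$, define
\[
G(u):=\min\{g(b):B(b-\beta)=u\}\,,\qquad F(u):=\|\ve_S-\Gamma u\|+G(u)\,.
\]
The function $G$ is finite and convex. The vector $\hu:=B(\bh_{S,g}-\beta)$ minimizes $F$, and $R(\bh_{S,g})=\|\hu\|^2$. Let $h\sim N_d(0,I_d)$ and $\xi\sim N_m(0,I_m)$ be independent, and put
\[
\hat{f}(\rho):=\max_{\|u\|\le\rho}(h\cdot u-G(u))\,,\qquad \hat{\psi}(\rho):=\|\ve_S-\rho\xi\|-\hat{f}(\rho)\,.
\]
Since $B^Th$ has the law of $W$, we have $\ee\hat{f}(\rho)=f_g(\rho)$. For every realization, $\hat{f}$ is concave, and therefore $\hat{\psi}$ is convex.

We use the inequality of \cite{gordon85} in the form given by \cite{toh15}. Let $U\subseteq\rr^d$ and $A\subseteq\rr^m$ be compact sets, not necessarily convex, and let $\phi$ be continuous on $U\times A$. Then for every real $x$,
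\begin{align}
&\pp\Bigl(\min_{u\in U}\max_{a\in A}\bigl(a^T\Gamma u+\phi(u,a)\bigr)<x\Bigr)\nonumber\\
&\qquad\le2\,\pp\Bigl(\min_{u\in U}\max_{a\in A}\bigl(\|u\|\,\xi\cdot a+\|a\|\,h\cdot u+\phi(u,a)\bigr)\le x\Bigr)\,.\label{gordon}
\end{align}
We also use Gaussian concentration: an $L$-Lipschitz function of a standard Gaussian vector has variance at most $L^2$, and exceeds its mean by $L\sqrt{2t}$ with probability at most $e^{-t}$.
\begin{lmm}\label{complmm}
For every closed interval $J\subseteq[0,\infty)$ and every real $x$,
\begin{equation}\label{lower}
\pp\Bigl(\inf_{\|u\|\in J}F(u)<x\Bigr)\le2\,\pp\Bigl(\inf_{\rho\in J}\hat{\psi}(\rho)\le x\Bigr)\,.
\end{equation}
Moreover, for every $\rho\ge0$,
\begin{equation}\label{upper}
\pp\bigl(\Gamma\hu\ne\ve_S,\ F(\hu)>x\bigr)\le2\,\pp\bigl(\max\{\|\ve_S\|,\|\ve_S-\rho\xi\|\}-\hat{f}(\rho)\ge x\bigr)\,.
\end{equation}
\end{lmm}
\begin{proof}
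Write $F(u)=\max_{\|a\|=1}(a\cdot(\ve_S-\Gamma u)+G(u))$. For bounded $J$, apply \eqref{gordon} after changing the signs of $\Gamma$, $\xi$ and $h$. The min-max on its right side becomes
\[
\min_{\|u\|\in J}\bigl(\bigl\|\ve_S-\|u\|\xi\bigr\|-h\cdot u+G(u)\bigr)\ge\min_{\rho\in J}\hat{\psi}(\rho)\,.
\]
This proves \eqref{lower} for bounded $J$. The general case follows by taking an increasing union of events.

Next, suppose that $\Gamma\hu\ne\ve_S$, and let $\hat{a}$ be the unit vector in the direction of $\ve_S-\Gamma\hu$. The residual norm is differentiable at $\hu$, so $\Gamma^T\hat{a}\in\partial G(\hu)$. Hence $\hu$ minimizes $\hat{a}\cdot(\ve_S-\Gamma u)+G(u)$ over $\rr^d$, and the minimum is $F(\hu)$. Therefore
\[
F(\hu)\le V:=\max_{\|a\|=1}\min_{\|u\|\le\rho}\bigl(a\cdot(\ve_S-\Gamma u)+G(u)\bigr)\,.
\]
Now $-V$ is a min-max, so \eqref{gordon} applies with the roles of $a$ and $u$ exchanged. It gives $\pp(V>x)\le2\,\pp(V'\ge x)$, where
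\begin{align*}
V'&:=\max_{\|a\|=1}\min_{\|u\|\le\rho}\bigl(a\cdot(\ve_S-\|u\|\xi)-h\cdot u+G(u)\bigr)\\
&\le\min_{\|u\|\le\rho}\bigl(\bigl\|\ve_S-\|u\|\xi\bigr\|-h\cdot u+G(u)\bigr)\,.
\end{align*}
Take $u$ to be a maximizer in the definition of $\hat{f}(\rho)$. By convexity, the first term on the right is at most $\max\{\|\ve_S\|,\|\ve_S-\rho\xi\|\}$. This proves \eqref{upper}.
\end{proof}
\begin{proof}[Proof of Theorem \ref{concthm}]
Let $\psi(\rho):=(\|\ve_S\|^2+m\rho^2)^{1/2}-f_g(\rho)$ and $r:=r_{S,g}$. Both $\hat{f}(\rho)$ and $\|\ve_S-\rho\xi\|$ are $\rho$-Lipschitz functions of Gaussian vectors. By the variance bound, the mean of the latter is within $\rho$ of $(\|\ve_S\|^2+m\rho^2)^{1/2}$. Since $2\sqrt{2t}+1\le4\sqrt{t}$, for each fixed $\rho$ there is an event $E_\rho$ of probability at least $1-4e^{-t}$ on which
\begin{align}
|\hat{\psi}(\rho)-\psi(\rho)|&\le4\rho\sqrt{t}\,,\label{e1}\\
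\max\{\|\ve_S\|,\|\ve_S-\rho\xi\|\}-\hat{f}(\rho)&\le\psi(\rho)+4\rho\sqrt{t}\,.\label{e2}
\end{align}
On $[0,4\sigma]$, the second derivative of the first term of $\psi$ is
\[
\frac{\sqrt{m}\,\sigma_S^2}{(\sigma_S^2+\rho^2)^{3/2}}\ge\mu:=\frac{c\sqrt{n}}{\sigma}\,.
\]
The term $-f_g$ is convex, and $r$ minimizes $\psi$ on this interval. Thus
\begin{equation}\label{strong}
\psi(\rho)\ge\psi(r)+\mu(\rho-r)^2/2\qquad\text{for }0\le\rho\le4\sigma\,.
\end{equation}
Let $\Delta$ be the positive solution of $\mu\Delta^2/2=16(r+\Delta)\sqrt{t}$, and let $w:=(r+\Delta)\sqrt{t}$. By \eqref{upper} and \eqref{e2} with $\rho=r$, outside an event of probability at most $8e^{-t}$, either the fit interpolates or
\begin{equation}\label{value}
F(\hu)\le\psi(r)+5w\,.
\end{equation}

Suppose that $r+\Delta\le4\sigma$. On $E_r\cap E_{r+\Delta}$, the inequalities \eqref{e1} and \eqref{strong} give
\[
\hat{\psi}(r+\Delta)\ge\psi(r)+12w>\hat{\psi}(r)\,.
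\]
Since $\hat{\psi}$ is convex, it follows that $\hat{\psi}\ge\psi(r)+12w$ on the whole of $[r+\Delta,\infty)$. So by \eqref{lower}, outside an event of probability at most $16e^{-t}$, we have $F(u)\ge\psi(r)+11w$ for all $u$ with $\|u\|\ge r+\Delta$. If $r-\Delta\ge0$, the same argument gives the same bound for all $u$ with $\|u\|\le r-\Delta$. Comparing with \eqref{value}, we see that with probability at least $1-40e^{-t}$, either the fit interpolates or
\[
\bigl|\min\{\|\hu\|,4\sigma\}-r\bigr|\le\Delta\,.
\]
(If $r+\Delta>4\sigma$ or $r-\Delta<0$, the corresponding half of this inequality is automatic.) Finally, let $\tau:=\sigma\sqrt{t/n}$. Then $\Delta\le C(\sqrt{r\tau}+\tau)$, and Young's inequality gives $\Delta(2r+\Delta)\le\delta r^2+C\tau^2/\delta^3$.
\end{proof}

\subsection{Proofs of Theorems \ref{curvethm} and \ref{mainthm}}
Let
\[
q_S(\rho):=\frac{\sqrt{|S|}\,\rho}{(\sigma_S^2+\rho^2)^{1/2}}\,,
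\]
which is the derivative of $(\|\ve_S\|^2+|S|\rho^2)^{1/2}$. Write $f'_-$ and $f'_+$ for the left and right derivatives of $f_g$. The definition of $r_{S,g}$ gives
\begin{equation}\label{foc}
\begin{aligned}
q_S(r_{S,g})&\le f'_-(r_{S,g})&&\text{if }r_{S,g}>0\,,\\
q_S(r_{S,g})&\ge f'_+(r_{S,g})&&\text{if }r_{S,g}<4\sigma\,.
\end{aligned}
\end{equation}
\begin{proof}[Proof of Theorem \ref{curvethm}]
By \eqref{foc} and the concavity of $f_g$, if $r_{S,g}<r_{T,g}$ for two sets $S$ and $T$, then $q_T(r_{T,g})\le q_S(r_{S,g})$. Let $\sigma_k:=\sigma_{S_k}$.

The first claim is obvious unless $r_k<r$. In that case $q_{[n]}(r)\le q_{S_k}(r_k)$, and since $|S_k|\le n$, this implies that
\[
r^2(\sigma_k^2+r_k^2)\le r_k^2(\sigma^2+r^2)\,.
\]
Hence $r^2\le r_k^2\sigma^2/\sigma_k^2\le r_k^2/(1-\gamma)$.

The second claim is obvious unless $r<r_k$. In that case $q_{S_k}(r_k)\le q_{[n]}(r)$, which says that
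\[
(K-1)r_k^2(\sigma^2+r^2)\le Kr^2(\sigma_k^2+r_k^2)\,.
\]
Hence $r_k^2((K-1)\sigma^2-r^2)\le Kr^2\sigma_k^2\le(1+\gamma)Kr^2\sigma^2$.
\end{proof}
The next lemma is the standard part of the analysis of cross-validation.
\begin{lmm}\label{vallmm}
Let $b_1,\ldots,b_K$ be random vectors such that $b_k$ is independent of $X_{I_k}$, and let $\bar{R}:=K^{-1}\sum_kR(b_k)$. If $\delta\in(0,1)$, $t>0$ and $n\ge16Kt/\delta^2$, then with probability at least $1-4Ke^{-t}$,
\[
\biggl|\frac1n\sum_{k=1}^K\|Y_{I_k}-X_{I_k}b_k\|^2-\sigma^2-\bar{R}\biggr|\le2\delta\bar{R}+\frac{2\sigma^2Kt}{\delta n}\,.
\]
\end{lmm}
\begin{proof}
Let $l=n/K$. Given $b_k$, we can write $X_{I_k}(b_k-\beta)=\sqrt{R(b_k)}\,\zeta$, where $\zeta\sim N_l(0,I_l)$. By the Gaussian and chi-squared tail bounds \citep{lm00}, with probability at least $1-4e^{-t}$,
\[
|\ve_{I_k}\cdot\zeta|\le\|\ve_{I_k}\|\sqrt{2t}\qquad\text{and}\qquad\bigl|\|\zeta\|^2-l\bigr|\le2\sqrt{lt}+2t\le\delta l\,.
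\]
On this event, expanding the square gives
\[
\bigl|\|Y_{I_k}-X_{I_k}b_k\|^2-\|\ve_{I_k}\|^2-lR(b_k)\bigr|\le2\delta lR(b_k)+\frac{2t\|\ve_{I_k}\|^2}{\delta l}\,.
\]
Now sum over $k$ and divide by $n$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $t':=t+\log64$, so that $t'\le4t$. Apply Theorem \ref{concthm} with $t'$ to every $g\in\mg$ and each of the sets $[n],S_1,\ldots,S_K$. Apply Lemma \ref{vallmm} with $t'$ to every $g\in\mg$. The total probability of failure is at most $(40(K+1)+4K)|\mg|e^{-t'}\le\alpha$. Assume that there is no failure, and that $R^*\le\sigma^2/2$.

Let $\mathcal{E}:=\sigma^2Kt/(\delta^3n)$, and write $x\prec y$ if $x\le(1+C\delta)y+C\mathcal{E}$. None of the constants $C$ below depends on $C_0$. Since $\delta\le1/C_0$ and $\mathcal{E}\le\sigma^2/C_0$, we may choose $C_0$ so that every use of $x\prec y$ implies $x\le1.1y+0.1\sigma^2$. Define
\[
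\Phi(x):=\frac{Kx}{K-1-x/\sigma^2}\,.
\]
On $[0,2\sigma^2/3]$, we have $\Phi(x)\ge x$ and $0\le\Phi'(x)\le18$. Also, $\Phi(R^*)\le2\sigma^2$.

Let $g^*$ be an admissible penalty that attains $R^*$. By Theorem \ref{concthm}, $r_{[n],g^*}^2\prec R^*$, and in particular $r_{[n],g^*}^2\le2\sigma^2/3$. Theorem \ref{curvethm} gives $r_{S_k,g^*}^2\prec\Phi(R^*)$ for every $k$. This is well below $16\sigma^2$, so Theorem \ref{concthm} gives
\[
R(\bh_{S_k,g^*})\prec\Phi(R^*)\qquad\text{for every }k.
\]
Since $\CV(\hat{g})\le\CV(g^*)$, Lemma \ref{vallmm} shows that $K^{-1}\sum_kR(\bh_{S_k,\hat{g}})\prec\Phi(R^*)$. So there is some $k$ with $R(\bh_{S_k,\hat{g}})\prec\Phi(R^*)$.

We now retrace these steps with the admissible penalty $\hat{g}$. Theorem \ref{concthm} gives $r_{S_k,\hat{g}}^2\prec\Phi(R^*)$. The first claim of Theorem \ref{curvethm} gives $r_{[n],\hat{g}}^2\prec\Phi(R^*)$. This is again well below $16\sigma^2$, so a last application of Theorem \ref{concthm} gives $R(\bh)\prec\Phi(R^*)$, which is the required inequality.
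\end{proof}

\subsection{Proof of Theorem \ref{normthm}}
Keep the notation $t'$, $\mathcal{E}$ and $\prec$, and let $D:=D(\lambda_0)$. For $\theta>0$, let
\[
\hat{D}(\theta):=\sup\{h\cdot Bv-\theta N'(\beta;v):\|Bv\|\le1\}\,.
\]
This has mean $D(\theta)$, and it is a $1$-Lipschitz function of $h$ when that mean is finite. We have $N(\beta+v)\ge N(\beta)+N'(\beta;v)$, and $N'(\beta;\cdot)$ is positively homogeneous. So for the penalty $\theta N$,
\begin{equation}\label{linear}
\hat{f}(\rho)\le-\theta N(\beta)+\rho\hat{D}(\theta)\,.
\end{equation}

First we show that $\lambda N$ is admissible. Let $S$ be one of $[n],S_1,\ldots,S_K$. Let $\xi_1$ be the component of $\xi$ along $\ve_S$, and let $\xi_\perp$ be its projection orthogonal to $\ve_S$. With probability at least $1-4e^{-t'}$,
\[
\hat{D}(\lambda_0)\le D+\sqrt{2t'}\,,\qquad|\xi_1|\le\sqrt{2t'}\,,\qquad\|\xi_\perp\|\ge\sqrt{n}/2\,.
\]
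Let $a:=2(D+2\sqrt{2t'})/\sqrt{n}$. If $C_0$ is large enough, then $a^2\le\delta/4$. On the above event, the Cauchy--Schwarz inequality gives, for all $\rho\ge0$,
\begin{align*}
\|\ve_S-\rho\xi\|&\ge\sqrt{1-a^2}\,(\|\ve_S\|-\rho\xi_1)+a\rho\|\xi_\perp\|\\
&\ge(1-\delta/4)\|\ve_S\|+\rho\hat{D}(\lambda_0)\,.
\end{align*}
Combine this with \eqref{linear} and \eqref{lower}, for the penalty $\lambda_0N$ and $J=[0,\infty)$. It follows that with probability at least $1-8e^{-t'}$,
\[
\|Y_S-X_Sb\|+\lambda_0N(b)\ge\lambda_0N(\beta)+(1-\delta/3)\|\ve_S\|\qquad\text{for all }b\,.
\]
On this event, every $b$ with $X_Sb=Y_S$ satisfies
\[
\lambda(N(b)-N(\beta))\ge(1+\delta)(1-\delta/3)\|\ve_S\|>\|\ve_S\|\,.
\]
Such a $b$ has a larger objective value than $\beta$ in \eqref{fit}, so it is not a minimizer. Thus $\lambda N$ is admissible with probability at least $1-8(K+1)e^{-t'}\ge1-\alpha$.

Next we bound its error. The function
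\[
x\mapsto\ee\bigl(\sup\{xW\cdot v-\lambda_0N'(\beta;v):v^T\Sigma v\le1\}\bigr)
\]
is convex and even, so its value at $\lambda_0/\lambda$ is at most its value at $1$. This says that $D(\lambda)\le(\lambda/\lambda_0)D\le(1+2\delta)D$. Let $g=\lambda N$ and $r=r_{[n],g}$. By \eqref{linear}, and because $f_g(0)\ge-g(\beta)$, we have $f_g(\rho)-f_g(0)\le\rho D(\lambda)$. If $r>0$, then \eqref{foc} and concavity give $q_{[n]}(r)\le D(\lambda)$. In any case,
\[
r^2\le\frac{\sigma^2D(\lambda)^2}{n-D(\lambda)^2}\le(1+C\delta)\frac{\sigma^2D^2}{n}\,.
\]
So on the event used in the proof of Theorem \ref{mainthm}, if $g$ is admissible, then $R^*\prec\sigma^2D^2/n$. In particular $R^*\le\sigma^2/2$ and $(R^*)^2/\sigma^2\le C\delta\sigma^2D^2/n+C\mathcal{E}$. Since $\Phi(R^*)\le KR^*/(K-1)+C(R^*)^2/\sigma^2$, Theorem \ref{mainthm} completes the proof.

\subsection{Proofs of Theorems \ref{lassothm} and \ref{matthm}}
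If $w\in\lambda_0\partial N(\beta)$, then $\lambda_0N'(\beta;v)\ge w\cdot v$. So when $\Sigma\succeq\nu I_p$,
\begin{equation}\label{distbd}
D(\lambda_0)^2\le\nu^{-1}\,\ee\bigl(\dist(W,\lambda_0\partial N(\beta))^2\bigr)\,.
\end{equation}
What remains is a standard computation, as in \cite{chandrasekaran12}.

For Theorem \ref{lassothm}, take $\lambda_0=\sqrt{2\log(p/s)}$. Then $\lambda_0\ge1$, and the grid contains a point between $(1+\delta)\lambda_0$ and $(1+2\delta)\lambda_0$. Each coordinate in the support of $\beta$ contributes at most $1+\lambda_0^2$ to the expectation in \eqref{distbd}. Each other coordinate contributes at most $\ee(|z|-\lambda_0)_+^2\le e^{-\lambda_0^2/2}=s/p$, where $z\sim N(0,1)$. Thus $D(\lambda_0)^2\le2s\log(ep/s)/\nu$, and Theorem \ref{normthm} applies.

For Theorem \ref{matthm}, take $\lambda_0=\sqrt{l_1}+\sqrt{l_2}$. The squared distance is convex and $\Sigma\preceq I_p$, so by Jensen's inequality we may replace $W$ in \eqref{distbd} by a matrix of i.i.d.\ $N(0,1)$ entries. Let $M=ULV^T$ be the compact singular value decomposition, and let $W_\perp:=(I-UU^T)W(I-VV^T)$. The set $\lambda_0\partial N(M)$ contains $\lambda_0UV^T+W'$, where $W'$ is obtained by truncating the singular values of $W_\perp$ at $\lambda_0$. Let $\|\cdot\|_{\mathrm{op}}$ be the spectral norm. Since $\ee\|W_\perp\|_{\mathrm{op}}\le\lambda_0$, Gaussian concentration bounds the expectation in \eqref{distbd} by
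\[
s(l_1+l_2)+s\lambda_0^2+l_1\,\ee(\|W_\perp\|_{\mathrm{op}}-\lambda_0)_+^2\le3s(l_1+l_2)+2l_1\le4s(l_1+l_2)\,.
\]
Again Theorem \ref{normthm} applies.

\subsection{Proof of Theorem \ref{badthm}}
In this proof $K$ is fixed and limits are taken as $p\to\infty$. Let
\[
d:=\frac{p-1}{2}\,,\quad\ell:=\log d\,,\quad\eta:=\frac{1}{10K}\,,\quad a:=\frac{10}{\eta}\,,\quad b^2:=\frac{\eta a^2}{\ell}\,,\quad H:=\frac{\ell^{3/2}}{a}\,,
\]
with $b>0$. Note that $b\to0$. Let $U,V,E_1,\ldots,E_d$ be i.i.d.\ $N(0,1)$ latent variables. The $p$ covariates are
\[
\frac{U+bV}{\sqrt{1+b^2}}\qquad\text{and}\qquad\frac{U\pm aE_j}{\sqrt{1+a^2}}\,,\quad1\le j\le d\,.
\]
The regression function is $HU/\sqrt{n}$, which is a combination of the two covariates with $j=1$. Identify a linear combination of covariates with its vector of latent coefficients in $\rr^{d+2}$. Measure these coefficients, and also $\lambda$, in units of $n^{-1/2}$. The truth is then $(H,0,\ldots,0)$. If $\hu$ is the latent error vector of $\bt_{S,\lambda}$, then $R(\bt_{S,\lambda})=\|\hu\|^2/n$.

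Let $S$ be one of $[n],S_1,\ldots,S_K$, and let $\Gamma$ be the matrix of latent variables for the observations in $S$. Given $\ve$, we have $\sqrt{n}\,\Gamma^T\ve_S/|S|=\theta z$, where $z$ is a standard Gaussian vector and $\theta=\sqrt{n}\|\ve_S\|/|S|$. In probability, $\theta\to1$ if $S=[n]$, and $\theta\to\sqrt{K/(K-1)}$ otherwise. Let $\tu$ be the error of the Lasso in which $\Gamma^T\Gamma/|S|$ is replaced by the identity. That is, $\tu=\theta z-w$, where $w$ is the Euclidean projection of $(H,0,\ldots,0)+\theta z$ on to the polytope
\begin{equation}\label{poly}
|w_U+bw_V|\le\lambda\sqrt{1+b^2}\,,\qquad|w_U|+a|w_j|\le\lambda\sqrt{1+a^2}\quad(1\le j\le d)\,.
\end{equation}
The map from $\theta z$ to $\tu$ is a proximal map, so it is $1$-Lipschitz. By the optimality conditions, it sends $\theta z+(I-\Gamma^T\Gamma/|S|)\hu$ to $\hu$. Since $n\ge Cp$, we have $\|I-\Gamma^T\Gamma/|S|\|_{\mathrm{op}}\le1/2$ with probability tending to one. On this event $\|\hu-\tu\|\le\|\hu\|/2$, and so
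\begin{equation}\label{transfer}
\tfrac23\|\tu\|\le\|\hu\|\le2\|\tu\|\qquad\text{for all }\lambda\,.
\end{equation}
\begin{lmm}\label{seqlmm}
Let $L:=\theta\sqrt{2\ell}$. With probability tending to one, the following statements hold simultaneously for all $\lambda>0$.
\begin{enumerate}[\indent\upshape(i)]
\item If $\lambda\le(1-\eta)L$, then $\|\tu\|^2\ge\ell^3$.
\item If $1+1/(4a)\le\lambda/L\le1+1/(2a)$, then $\|\tu\|^2\le C\ell$.
\item If $\lambda\ge(1+2\eta)L$, then $\|\tu\|^2\ge\eta\ell^2/4$.
\end{enumerate}
\end{lmm}
\begin{proof}
We may assume that $0.9\le\theta\le1.5$, that $|z_U|$ and $|z_V|$ are at most $\ell^{1/4}$, and that $\theta|z_j|\le L$ for $1\le j\le d$.

(i) By \eqref{poly}, $|w_j|\le\lambda\sqrt{1+a^2}/a\le(1-\eta/2)L$. With probability tending to one, at least $d^{\eta/4}$ indices $j$ satisfy $\theta|z_j|\ge(1-\eta/4)L$. Each of them contributes at least $(\eta L/4)^2$ to $\|\tu\|^2$.

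(ii) For $x>0$, let $e(x)\in\rr^d$ have entries $\operatorname{sign}(z_j)(\theta|z_j|-x)_+$. Choose $x_-<x_+$ so that, given $\ve$,
\[
\ee|e(x_-)|_1=2\ell^{3/2}\qquad\text{and}\qquad\ee|e(x_+)|_1=\ell^{3/2}/2\,.
\]
The Gaussian tail asymptotics give $x_\pm=(1+o(1))L$. Comparing the Gaussian tail with an exponential tail shows that
\[
\ee(|z_1|-y)_+^k\le k!\,y^{1-k}\,\ee(|z_1|-y)_+\qquad\text{for }y>0\text{ and integers }k\ge1\,.
\]
Thus $\ee\|e(x_\pm)\|^2\le C\ell$ and $\sum_j\ee(e_j(x_-)^4)\le C$. By Chebyshev's inequality, with probability tending to one, $|e(x_\pm)|_1$ is $1+o(1)$ times its mean and $\|e(x_-)\|^2\le C\ell$.

For $x\in[x_-,x_+]$, let $\omega(x):=\lambda\sqrt{1+a^2}-ax$. The assumption on $\lambda$ gives $0.2L\le\omega(x)\le0.6L$ for large $p$. Therefore $a(H+\theta z_U-\omega(x))=(1+o(1))\ell^{3/2}$. By continuity, there is some $x\in[x_-,x_+]$ with
\[
|e(x)|_1=a(H+\theta z_U-\omega(x))\,.
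\]
Consider the fit $(|e(x)|_1/a,\,0,\,e(x))$. It is a positive combination of the covariates $U+\operatorname{sign}(z_j)aE_j$ with $e_j(x)\ne0$. Its residual has $w_U=\omega(x)$, $w_V=\theta z_V$ and $w_j=\operatorname{sign}(z_j)\min\{\theta|z_j|,x\}$. This residual satisfies \eqref{poly}, and its inner product with each normalized covariate that is used equals $\lambda$. So this fit is the solution, and
\[
\|\tu\|^2=(\theta z_U-\omega(x))^2+\|e(x)\|^2\le C\ell\,.
\]

(iii) Note that $H^2b^2=\eta\ell^2$ and $Hb^2=\eta a\sqrt{\ell}$. Suppose that $\|\tu\|\le Hb/2$. Then for large $p$,
\[
b|w_V|\le b\theta|z_V|+Hb^2/2\le\eta a\sqrt{\ell}\,,
\]
and the first constraint in \eqref{poly} gives $|w_U|\le2\lambda+\eta a\sqrt{\ell}$. Hence
\[
\frac{\lambda\sqrt{1+a^2}-|w_U|}{a}\ge\Bigl(1-\frac{2}{a}\Bigr)\lambda-\eta\sqrt{\ell}\ge(1+1.7\eta)L-0.8\eta L>L\,.
\]
Given $w_U$, the coordinate $w_j$ of the projection is a truncation of $\theta z_j$, so $|w_j|\le L$. Thus the constraints indexed by $j$ are all slack, and the corresponding coefficients vanish. The fit is then a multiple of $(1,b,0,\ldots,0)$. But the distance from $(H,0,\ldots,0)$ to this line is $Hb/\sqrt{1+b^2}>Hb/2$, which is a contradiction.
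\end{proof}
\begin{proof}[Proof of Theorem \ref{badthm}]
All statements below hold with probability tending to one. By the assumption on $\Lambda$, some grid point lies in the range (ii) for the whole sample. With \eqref{transfer}, this proves the first claim.

Similarly, some grid point lies in the range (ii) for all $K$ training sets at once. Apply Lemma \ref{vallmm} to each grid point, with $\delta=1/4$ and $t=\log p$. It shows that
\[
\frac1K\sum_{k=1}^KR(\bt_{S_k,\tilde{\lambda}})\le\frac{CK\ell}{n}=o\Bigl(\frac{\ell^3}{n}\Bigr)\,.
\]
So by (i) and \eqref{transfer}, $\tilde{\lambda}$ exceeds $(1-\eta)L$ for some training set. Since $\sqrt{K/(K-1)}\ge1+5\eta$, we get
\[
\tilde{\lambda}\ge(1-\eta)(1+5\eta-o(1))\sqrt{2\ell}\ge(1+3\eta)\sqrt{2\ell}\,.
\]
Thus $\tilde{\lambda}$ lies in the range (iii) for the whole sample. By \eqref{transfer}, $R(\bt_{[n],\tilde{\lambda}})\ge\eta\ell^2/(9n)$, which proves the second claim.
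\end{proof}

\end{document}
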